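\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Sharp scattering threshold for gKdV]{The sharp scattering threshold for the focusing generalized KdV equation with ninth power nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}\noindent
We consider the focusing generalized Korteweg--de Vries equation with ninth power nonlinearity, which is $L^2$-supercritical. We prove that every $H^1$ solution below the mass-energy and gradient thresholds of the soliton scatters. The main point is a monotonicity formula valid all the way up to the soliton. It is obtained by subtracting from Tao's functional a multiple of an interaction functional between the mass and energy densities. Its positivity follows from a sum of squares identity and a finite numerical check, which is recorded in a table.
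\end{abstract}

\section{Introduction}
We are concerned with the long time behavior of real solutions to
\begin{equation}\label{eq}
\left\{\aligned
&\partial_tu+\partial_x\big(\partial_x^2u+5u^9\big)=0,\qquad t\in\R,\ x\in\R,\\
&u(0,x)=u_0(x)\in H^1(\R).
\endaligned\right.
\end{equation}
Up to a multiplication of $u$ by a constant, this is the case $p=9$ of the focusing generalized Korteweg--de Vries equation (gKdV) $u_t+(u_{xx}+u^p)_x=0$.

Local well-posedness and small data scattering for $p\ge5$ are due to Kenig, Ponce and Vega \cite{KPV}. For the defocusing equation, Tao \cite{Tao} found that the center of the energy moves to the left faster than the center of the mass. This led to large data scattering for $p=5$, by Dodson \cite{Dodson} after the reduction of \cite{KKSV}, and for odd $p>5$, by Farah, Linares, Pastor and Visciglia \cite{FLPV}. In the focusing case the lack of such a formula is the main obstacle; see \cite{DG}. For $p=5$ it was overcome very recently by Zhang, Liu and Li \cite{ZLL}, who proved scattering below the mass of the soliton by means of a nonlinear function of the cumulative mass and energy; see also \cite{Crit}.

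For the focusing equation with $p>5$, Farah, Linares and Pastor \cite{FLP} proved global existence below the mass-energy and gradient thresholds of the soliton. By analogy with the Schr\"odinger equation \cite{KM,HR,DHR}, one expects all these solutions to scatter. The closest result is \cite{Super}, where $H^1$ scattering is obtained under certain scale-invariant conditions on the mass and the energy, below the level of the soliton. To our knowledge, scattering in the whole range of \cite{FLP} has remained open. In this work we prove it for \eqref{eq}.

The equation \eqref{eq} conserves the mass and the energy
$$
M(u)=\int u^2\,dx,\qquad E(u)=\int \big(u_x^2-u^{10}\big)\,dx.
$$
It is invariant under $u\mapsto\nu^{1/4}u(\nu^3t,\nu x)$, and so is the product $EM^3$. The soliton is $Q(x-t)$ with $Q(x)=\cosh(4x)^{-1/4}$. Since $Q_x^2=Q^2(1-Q^8)$, we have
$$
M(Q)=I:=\int_0^1\frac{d\rho}{\sqrt{1-\rho^4}}=1.311028\ldots,\qquad \|Q_x\|_{L^2}^2=\frac23I,\qquad E(Q)=\frac13I.
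$$

\begin{thm}\label{thm:main}
Let $u_0\in H^1(\R)$ satisfy
\begin{equation}\label{below}
E(u_0)M(u_0)^3<E(Q)M(Q)^3,\qquad \|\partial_xu_0\|_{L^2}\|u_0\|_{L^2}^3<\|\partial_xQ\|_{L^2}\|Q\|_{L^2}^3.
\end{equation}
Then the solution $u$ of \eqref{eq} is global, and there are $u_\pm\in H^1(\R)$ such that
$$
\|u(t)-e^{-t\partial_x^3}u_\pm\|_{H^1}\to0\quad\mbox{as }t\to\pm\infty.
$$
\end{thm}
\noindent The soliton gives equality in \eqref{below} and does not scatter, so the threshold is sharp. Theorem \ref{thm:main} is derived from a Liouville theorem.

\begin{thm}\label{thm:rigid}
Let $u_0$ satisfy \eqref{below}. If $\{u(t,\cdot+x(t)):t\ge0\}$ is precompact in $H^1(\R)$ for some function $x(t)$, then $u\equiv0$.
\end{thm}

We now describe the monotonicity formula. Put
\begin{align*}
\rho&=u^2,& j&=3u_x^2-9u^{10},\\
e&=u_x^2-u^{10},& k&=3u_{xx}^2-180u^8u_x^2+25u^{18}.
\end{align*}
Smooth solutions obey $(\partial_t+\partial_x^3)\rho=j_x$ and $(\partial_t+\partial_x^3)e=k_x$. Given constants $n$ and $\kappa$, let
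$$
Z=\int_{-\infty}^x(e-n\rho)\,dy,\qquad w=1-\kappa\rho,\qquad \ell=wk+(\kappa e-n)j.
$$
Then $(\partial_t+\partial_x^3)Z=k-nj$, and the product rule gives
\begin{equation}\label{local}
(\partial_t+\partial_x^3)(wZ)=\ell-\kappa\,\partial_x\big(3Z_x\rho_x+Zj\big).
\end{equation}
When $E(u)>0$, we choose the conserved quantities
\begin{equation}\label{nk}
n=\frac{E(u)}{M(u)},\qquad \kappa=\frac25(3n)^{-1/4},\qquad\mbox{and set}\quad \D(u)=\int\ell\,dx.
\end{equation}
With this $n$, the integral $\int Z\,dx$ is Tao's functional. The correction $\int Z\rho\,dx$ is a multiple of $\iint\operatorname{sgn}(x-y)\rho(x)e(y)\,dxdy$. It is an analogue of the one-dimensional interaction Morawetz functionals of \cite{CGT,PV}.

Let $S=E+M$ and $d=S(Q)=\frac43I$, and define the potential well
$$
\W=\{u\in H^1(\R):\ S(u)<d,\ \|u\|_{L^\infty}<1\}.
$$

\begin{prop}\label{prop:main}
There is a function $\gamma:(0,1)\to(0,\infty)$, bounded away from zero on compact sets, with the following property. If $u\in\W\cap H^2(\R)$ and $u\neq0$, then $E(u)>0$, the number $\mu=\|u\|_{L^\infty}^2(3n)^{-1/4}$ is less than $1$, and
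$$
\D(u)\ge\gamma(\mu)\|u\|_{L^\infty}^{14}.
$$
The first two conclusions hold for all $u\in\W\setminus\{0\}$.
\end{prop}

Since $\D(Q)=0$, there is no room for loss near the soliton. To prove Proposition \ref{prop:main}, we cut the line at a maximum point of $|u|$ and complete squares on each side, as in Sz.-Nagy's proof of the sharp Gagliardo--Nirenberg inequality \cite{Nagy}. The theorems then follow by the compactness and rigidity method of Kenig and Merle \cite{KM}, which was adapted to supercritical gKdV in \cite{FLPV}. We stress that the proof of Proposition \ref{prop:main} uses the value $p=9$, and we make no claim for other powers.

Section 2 contains the proof of Proposition \ref{prop:main}, and Section 3 the proofs of Theorems \ref{thm:main} and \ref{thm:rigid}.

\section{Proof of Proposition \ref{prop:main}}

Write $\beta=\sqrt{1-\rho^4}$ and
$$
a_i=\int_0^1\frac{\rho^i}{\beta}\,d\rho=\frac14B\Big(\frac{i+1}4,\frac12\Big).
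$$
Thus
\begin{equation}\label{moments}
a_0=I,\quad a_1=\frac\pi4,\quad a_2=\frac{\pi}{4I},\quad a_3=\frac12,\quad a_{i+4}=\frac{i+1}{i+3}a_i,\quad \int_0^1\rho^i\beta\,d\rho=a_i-a_{i+4}.
\end{equation}
Let $u\in H^1$ and $h=\|u\|_{L^\infty}$. On each side of a maximum point, $\rho=u^2$ runs through $(0,h^2)$. So for continuous functions $Y,U\ge0$ on $[0,h^2]$,
\begin{equation}\label{nagy}
\int\big(Y(\rho)u_x^2+U(\rho)\rho\big)\,dx\ge\int\sqrt{YU}\,|\rho_x|\,dx\ge2\int_0^{h^2}\sqrt{YU}\,d\rho.
\end{equation}
In particular,
\begin{equation}\label{action}
S(u)\ge2\int_0^{h^2}\beta\,d\rho\quad\mbox{if }h\le1,\qquad\mbox{and}\quad 2\int_0^1\beta\,d\rho=d.
\end{equation}

We first normalize the amplitude. Let $u\in\W\setminus\{0\}$ and $\tilde u=h^{-1}u(h^{-4}\cdot)$. The mass and energy of $\tilde u$ are $\tilde M=h^2M$ and $\tilde E=h^{-6}E$. By \eqref{action} and the definition of $\W$,
$$
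\tilde E+\tilde M\ge d>h^6\tilde E+h^{-2}\tilde M.
$$
It follows that
$$
\tilde M<d\,\frac{1-h^6}{h^{-2}-h^6}=d\,\frac{h^2+h^4+h^6}{1+h^2+h^4+h^6}<I.
$$
Hence $\tilde E>I/3>\tilde M/3$, which means that $E>0$ and $\mu<1$. Also $EM^3\le\frac{27}{256}S(u)^4<I^4/3$ by the arithmetic-geometric mean inequality. Finally, if $u\in H^2$, then $\D(u)=h^{14}\D(\tilde u)$.

We replace $u$ by $\tilde u$. For the rest of this section, $u\in H^2$, $\|u\|_{L^\infty}=1$, and
\begin{equation}\label{normal}
0<\mu<1,\qquad n=\frac1{3\mu^4},\qquad\kappa=\frac25\mu,\qquad E=nM,\qquad M<I\mu.
\end{equation}
We have to bound $\D$ from below by a positive function of $\mu$. Expanding $\ell$ and using $E=nM$, we find
\begin{equation}\label{DF}
\D=\F_{\kappa,n}(u)+(6n-3n^2)M,
\end{equation}
where
$$
\F_{\kappa,n}(u)=\int\Big(3wu_{xx}^2+3\kappa u_x^4-(180-168\kappa\rho)\rho^4u_x^2+(25-16\kappa\rho)\rho^9-6n\rho(1-\rho^4)\Big)dx.
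$$
Fix $x_0$ with $|u(x_0)|=1$, and let $\sigma=\operatorname{sgn}(x_0-x)$. For continuous $f$, and since $u_x(x_0)=0$,
\begin{equation}\label{sigma}
\int\sigma uu_xf(\rho)\,dx=\int_0^1f\,d\rho,\qquad\int\sigma u_xu_{xx}\,dx=0,\qquad\int\sigma\rho u_xu_{xx}\,dx=-\int\sigma uu_x^3\,dx.
\end{equation}

In the next lemma $\kappa$ and $n$ are free parameters.

\begin{lem}\label{lem:sos}
Let $0\le\kappa<1$ and $n,\alpha,\lambda\in\R$, and let $b,c$ be polynomials in $\rho$. Define
\begin{align*}
m&=\lambda-19+16\kappa+3(1-\kappa)b(1)^2+3\kappa c(1)^2,\\
Y&=\lambda+6-3\alpha^2-(180-168\kappa\rho)\rho^4+6(1+2\rho\partial_\rho)(wb)+6\kappa\rho c,\\
U&=m-6n+(6n-\lambda-6)\rho^4+(25-16\kappa\rho)\rho^8-3wb^2-3\kappa\rho c^2,
\end{align*}
so that $U(1)=0$. If $Y,U\ge0$ on $[0,1]$, then every $u\in H^2$ with $\|u\|_{L^\infty}=1$ satisfies
\begin{equation}\label{sos}
\F_{\kappa,n}(u)+(\lambda+6)E+mM\ge6\alpha\int_0^1(wb+\kappa\rho c)\,d\rho+2\int_0^1\sqrt{YU}\,d\rho.
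\end{equation}
\end{lem}
\begin{proof}
By \eqref{sigma} and an integration by parts,
\begin{align*}
3\int w(u_{xx}-\alpha\sigma u_x+ub)^2dx={}&\int\Big(3wu_{xx}^2+\big(3\alpha^2w-6(1+2\rho\partial_\rho)(wb)\big)u_x^2+3wb^2\rho\Big)dx\\
&-6\alpha\kappa\int\sigma uu_x^3\,dx-6\alpha\int_0^1wb\,d\rho,\\
3\kappa\int(u_x^2+\alpha\sigma uu_x-\rho c)^2dx={}&\int\Big(3\kappa u_x^4+(3\alpha^2-6c)\kappa\rho u_x^2+3\kappa\rho^2c^2\Big)dx\\
&+6\alpha\kappa\int\sigma uu_x^3\,dx-6\alpha\int_0^1\kappa\rho c\,d\rho.
\end{align*}
The cubic terms cancel in the sum. Hence the left side of \eqref{sos} equals the sum of these two nonnegative integrals and of
$$
6\alpha\int_0^1(wb+\kappa\rho c)\,d\rho+\int(Yu_x^2+U\rho)\,dx.
$$
Now apply \eqref{nagy}.
\end{proof}

We distinguish three ranges of $\mu$. The first one contains the functions close to $\pm Q$.

\begin{lem}\label{lem:near}
Assume \eqref{normal} and $\delta:=1-\mu\le0.05$. Then $\D\ge\delta(1.04-20.7\delta)>0$.
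\end{lem}
\begin{proof}
We choose the parameters so that both squares vanish at $Q$:
$$
\alpha=0,\qquad b=5\rho^4-1,\qquad c=1-\rho^4,\qquad\mbox{and}\quad\lambda=\frac2\delta-5.35>34.
$$
Then $m=\lambda+29-32\kappa$, $Y=\lambda+Y_1$ and $U=\beta^2(\lambda+Y_2)$, where
\begin{gather*}
Y_1=24\kappa\rho+90\rho^4-168\kappa\rho^5,\qquad Y_2=T+50\rho^4-56\kappa\rho^5-32\kappa r,\\
T=26-6n-32\kappa,\qquad r=\frac{\rho^4(1-\rho)}{1-\rho^4}.
\end{gather*}
From \eqref{normal} we get $11.2\le T\le11.2+4.8\delta-20\delta^2$. Since $\kappa\le\frac25$ and $r\le\rho^4$, we have $Y_1\ge0$ and $Y_2\ge11.2$. Therefore
$$
\big(\sqrt{\lambda+Y_1}+\sqrt{\lambda+Y_2}\big)^2\ge4\lambda+22.4-\frac{11.2^2}{4\lambda}\ge4\lambda+21.4=\frac8\delta,
$$
and so
$$
2\sqrt{YU}\ge\beta\Big(2\lambda+Y_1+Y_2-\frac\delta8(Y_1-Y_2)^2\Big).
$$
By \eqref{moments} and $\int_0^1r\rho^i\beta\,d\rho=a_{i+4}-a_{i+5}$,
$$
\int_0^1(2\lambda+Y_1+Y_2)\beta\,d\rho=I\Big(\frac43\lambda+\frac{92}3-4n-32\kappa\Big).
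$$
Thus \eqref{DF}, \eqref{sos} and $M<I\mu$ give
\begin{equation}\label{near}
\D\ge I(A_1-\lambda A_2)-\frac\delta8A_3,
\end{equation}
with
$$
A_1=\frac{92}3-29\mu-\frac4{3\mu^4}-\frac1{3\mu^7}-\frac{64}5\mu\delta,\qquad A_2=\mu+\frac1{3\mu^3}-\frac43,\qquad A_3=\int_0^1(Y_1-Y_2)^2\beta\,d\rho.
$$
The Taylor coefficients of $(1-\delta)^{-i}$ are positive, so the normalized remainders are largest at $\delta=0.05$. This gives
$$
A_1\ge\frac{128}{15}\delta-13\delta^2,\qquad A_2\le2\delta^2+3.61\delta^3,\qquad\lambda A_2\le4\delta-3.48\delta^2.
$$
In $A_3$ every term is given by \eqref{moments}, except the one containing $r^2$. For that one we use
$$
r=\frac{\rho^4}{(1+\rho)(1+\rho^2)}\le\frac{\rho^2+\rho^3}8
$$
on one of the two factors. We obtain
$$
A_3\le90.81-9.9887\,T+0.87402\,T^2-206.2\kappa+0.306\kappa T+198.1\kappa^2.
$$
The right side increases with $T$ in our range. Inserting the upper bound for $T$ and $\kappa=\frac25(1-\delta)$, we get $A_3\le39.17+65\delta$. The lemma now follows from \eqref{near}.
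\end{proof}

This is where the interaction term is used. With $\kappa=0$, the same computation gives a negative coefficient of $\delta$ for every choice of $\lambda$.

\begin{lem}\label{lem:mid}
Assume \eqref{normal} and $0.36\le\mu\le0.95$. Then $\D$ is bounded below by a positive absolute constant.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:sos} at the fourteen nodes $\mu_j$ of Table \ref{tab} and interpolate. At the node $\mu_j$ we take $\kappa_j=\frac25\mu_j$, $n_j=\frac13\mu_j^{-4}$, and
$$
b=b_0+b_1\rho+b_2\rho^4,\qquad c=c_0+c_1\rho+c_2\rho^4,
$$
with the exact decimal parameters $\alpha,\lambda,b_i,c_i$ shown in the table. Then
$$
Y=\lambda+6-3\alpha^2+6b_0+\big(18b_1+\kappa(6c_0-18b_0)\big)\rho+\kappa(6c_1-30b_1)\rho^2+(54b_2-180)\rho^4+\kappa(168-66b_2+6c_2)\rho^5.
$$

\begin{table}[ht]
\centering\footnotesize\setlength{\tabcolsep}{4pt}
\begin{tabular}{c|rr|rrr|rrr|rrrr}
$\mu_j$&$\alpha$&$\lambda$&$b_0$&$b_1$&$b_2$&$c_0$&$c_1$&$c_2$&$m$&$C_j$&$H_j$&$K_j$\\\hline
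0.95&0.25&31&$-0.9$&0.5&4.5&1.65&$-0.7$&$-0.9$&49.34945&77.93&0.039&380\\
0.93&0.32&21&$-0.85$&0.6&4.4&1.95&$-1.05$&$-0.85$&40.40198&61.45&0.053&330\\
0.89&0.48&13&$-0.75$&0.8&4.25&2.6&$-1.7$&$-0.75$&35.44271&50.51&0.108&410\\
0.84&0.65&6&$-0.55$&0.9&4.15&3.5&$-2.55$&$-0.7$&32.777&42.16&0.159&400\\
0.79&0.82&2&$-0.3$&1&4.05&4.5&$-3.4$&$-0.7$&34.50593&39.99&0.20&470\\
0.74&1&$-1$&0.15&1&3.95&5.5&$-4.3$&$-0.8$&39.8112&41.42&0.27&650\\
0.69&1.15&$-4$&0.7&1&3.85&7&$-5.4$&$-1$&48.61711&44.99&0.46&1100\\
0.63&1.35&$-8.5$&1.6&1&3.7&9.7&$-7.5$&$-1.3$&66.20872&51.77&0.84&2400\\
0.57&1.6&$-15$&3&0.9&3.7&13&$-9.5$&$-2.2$&104.57612&67.07&1.9&6400\\
0.54&1.75&$-21$&4.2&0.9&3.75&15&$-10$&$-3.4$&149.3294&83.38&3.3&8900\\
0.51&1.85&$-28$&5.5&1&3.8&17&$-10.5$&$-4.5$&212.05492&103.26&5.0&14500\\
0.45&2&$-46.5$&8.8&1.1&3.9&22&$-12$&$-7$&410.7224&148.2&11.9&42500\\
0.40&2.15&$-76$&14&1.4&4&29&$-15$&$-10.5$&861.8672&224.2&24.4&106000\\
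0.36&2.3&$-116$&21&1.8&4.15&38&$-19$&$-14.5$&1741.19682&335.6&42.6&
\end{tabular}
\medskip
\caption{The values of $m$ are exact, $C_j$ and $H_j$ are lower bounds, and $K_j$ is an upper bound on the interval between the node and the next one.}\label{tab}
\end{table}

The last integral in \eqref{sos} can be bounded below by a finite sum. The polynomials $U$ and $V=(1-\rho^4)Y$ have degree at most $9$ and vanish at $\rho=1$. Expand them in the Bernstein basis of degree $13$:
$$
U=\sum_{i=0}^{12}U_iB_i,\qquad V=\sum_{i=0}^{12}V_iB_i,\qquad B_i=\binom{13}i\rho^i(1-\rho)^{13-i}.
$$
Here the $i$-th coefficient of $\rho^l$ is $\binom il/\binom{13}l$. In every row of the table all the $U_i$ and $V_i$ are positive, so $Y,U\ge0$ on $[0,1]$. By the Cauchy--Schwarz inequality, $\sqrt{UV}\ge\sum\sqrt{U_iV_i}\,B_i$. Hence the right side of \eqref{sos} is at least
\begin{equation}\label{finite}
6\alpha\Big[b_0\Big(1-\frac\kappa2\Big)+b_1\Big(\frac12-\frac\kappa3\Big)+b_2\Big(\frac15-\frac\kappa6\Big)+\kappa\Big(\frac{c_0}2+\frac{c_1}3+\frac{c_2}6\Big)\Big]+\frac17\sum_{i=0}^{12}\omega_i\sqrt{U_iV_i},
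\end{equation}
where $\omega_i=14\int_0^1B_i\beta^{-1}d\rho$. By \eqref{moments}, the numbers $\omega_0,\dots,\omega_{12}$ are bounded below by
\begin{gather*}
1.0001,\quad1.0008,\quad1.0025,\quad1.0059,\quad1.0120,\quad1.0223,\quad1.0386,\\
1.0638,\quad1.1024,\quad1.1626,\quad1.2603,\quad1.4338,\quad1.8124.
\end{gather*}
Evaluating \eqref{finite}, we find that it exceeds the entry $C_j$ of the table. For instance, at $\mu_j=0.84$ the first term of \eqref{finite} is $2.93436$, and to within $0.01$,
\begin{align*}
(U_i)&=(27.85,27.15,26.64,26.30,26.11,26.05,26.08,26.12,26.02,25.48,23.93,20.37,13.15),\\
(V_i)&=(7.43,9.48,11.34,13.02,14.57,16.04,17.45,18.74,19.71,19.95,18.72,15.02,8.28);
\end{align*}
the value of \eqref{finite} is $42.17$ to two decimals. Thus, with $\lambda_j,m_j$ taken from the $j$-th row,
\begin{equation}\label{nodes}
\F_{\kappa_j,n_j}(u)+(\lambda_j+6)E+m_jM\ge C_j\qquad\mbox{for every }j.
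\end{equation}

Let $C(\mu)$, $\lambda(\mu)$, $m(\mu)$ and $\bar n(\mu)$ be the piecewise linear interpolants of $C_j$, $\lambda_j$, $m_j$ and $n_j$. The functional $\F_{\kappa,n}$ is affine in $(\kappa,n)$ and nonincreasing in $n$. Moreover $\kappa$ is linear in $\mu$, and $\bar n\ge n$ by convexity. So a convex combination of two neighboring inequalities \eqref{nodes}, together with \eqref{DF}, gives
$$
\D\ge C(\mu)-\big(m(\mu)+\lambda(\mu)n+3n^2\big)M.
$$
Since $0<M<I\mu$, we conclude that $\D\ge\min\{C(\mu),H(\mu)\}$, where
$$
H(\mu)=C(\mu)-I\Big(\mu\,m(\mu)+\frac{\lambda(\mu)}{3\mu^3}+\frac1{3\mu^7}\Big).
$$
It remains to see that $H>0$. At the nodes, $H(\mu_j)\ge H_j$. On $(\mu_{j+1},\mu_j)$ the slopes $m'$ and $\lambda'$ are constant, and
$$
H''=I\Big(-2m'+\frac{2\lambda'}{\mu^4}-\frac{4\lambda(\mu)}{\mu^5}-\frac{56}{3\mu^9}\Big)\le K_j.
$$
Hence for $\mu=(1-\tau)\mu_j+\tau\mu_{j+1}$ with $0\le\tau\le1$,
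$$
H(\mu)\ge(1-\tau)H_j+\tau H_{j+1}-\frac12K_j(\mu_j-\mu_{j+1})^2\tau(1-\tau).
$$
The right side is positive on $[0,1]$ as soon as
$$
\sqrt{H_j}+\sqrt{H_{j+1}}>(\mu_j-\mu_{j+1})\sqrt{K_j/2},
$$
and the table shows that this holds on all thirteen intervals.
\end{proof}

For small $\mu$ the function $u$ may oscillate many times, and we argue differently.

\begin{lem}\label{lem:far}
Assume \eqref{normal} and $\mu\le0.36$. Then $\D\ge1$.
\end{lem}
\begin{proof}
Here $n\ge19.8$ and $\kappa\le0.144$. Let
$$
\theta=\frac1M\int\rho^5dx\in[0,1],\qquad G=\int u_x^2\,dx=(n+\theta)M,\qquad N=n-\frac73\theta,\qquad L=N+\frac23,
$$
and define
$$
\Omega=u_{xx}+Nu+\frac{10}3u^9,\qquad P=u_x^2+N\rho+\frac23\rho^5,\qquad\Theta=u(4u_x^2-P).
$$
Note that $P_x=2u_x\Omega$ and $\rho\Omega+\Theta=\rho u_{xx}+3uu_x^2+\frac83u^{11}$. Integrating by parts, we obtain
\begin{align*}
\int(k-nj)\,dx&=\int\Big(3\Omega^2-8N\rho^5-\frac73\theta\rho^5-\frac{25}3\rho^9\Big)dx,\\
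\int(ej-\rho k)\,dx&=\int\Big(-3\Omega(\rho\Omega+\Theta)+8N\rho^6+\frac{32}3\rho^{10}\Big)dx.
\end{align*}
Since $\ell=k-nj+\kappa(ej-\rho k)$, this gives
\begin{equation}\label{far}
\D\ge3\|\Omega\|_{L^2}^2-3\kappa\int\Omega(\rho\Omega+\Theta)\,dx-\Big(8L+\frac{16}3\Big)M.
\end{equation}

We have $\int\sigma u_x\Omega\,dx=P(x_0)=L$. So we may write $\Omega=a\sigma u_x+\Omega_1$, with $a=L/G$ and
$$
\|\Omega\|_{L^2}^2=\frac{L^2}G+\|\Omega_1\|_{L^2}^2.
$$
By \eqref{sigma}, $\int\sigma u_x(3\rho\Omega+\Theta)\,dx=L+\frac89$. Also
$$
\Omega(\Omega-3a\sigma u_x)=\Omega_1^2-a\sigma u_x\Omega_1-2a^2u_x^2\le\frac98\Omega_1^2.
$$
Therefore
\begin{align}
\int\Omega(\rho\Omega+\Theta)\,dx&=\int\rho\,\Omega(\Omega-3a\sigma u_x)\,dx+a\Big(L+\frac89\Big)+\int\Omega_1\Theta\,dx\notag\\
&\le\frac98\|\Omega_1\|_{L^2}^2+\Big(1+\frac8{9L}\Big)\frac{L^2}G+\|\Omega_1\|_{L^2}\|\Theta\|_{L^2}.\label{cross}
\end{align}

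To estimate $\Theta$, we use the identity $(y+z)^3-z(3y-z)^2=y(y-3z)^2$ with $y=u_x^2$ and $z=P-u_x^2\ge N\rho$. It yields $N\Theta^2\le P^3$. Moreover $\|P\|_{L^\infty}\le\sqrt G\,\|\Omega\|_{L^2}$ and $\int P\,dx\le2G$. Hence, by \eqref{normal},
$$
\kappa^2\|\Theta\|_{L^2}^2\le\frac{2\kappa^2G^2}N\|\Omega\|_{L^2}^2\le\frac{8I^2}{75}\,\frac{(n+1)^2}{n(n-\frac73)}\|\Omega\|_{L^2}^2\le0.48^2\|\Omega\|_{L^2}^2.
$$
It follows that
$$
\kappa\|\Omega_1\|_{L^2}\|\Theta\|_{L^2}\le0.48\Big(\frac15\|\Omega\|_{L^2}^2+\frac54\|\Omega_1\|_{L^2}^2\Big)\le0.096\frac{L^2}G+0.7\|\Omega_1\|_{L^2}^2.
$$
We insert this and \eqref{cross} into \eqref{far}. Since $L\ge n-\frac53>18$, we get
$$
\D\ge\frac94\frac{L^2}G-8.3LM=\frac LG\Big(\frac94L-8.3\,GM\Big).
$$
Finally, $L\ge0.915n$, $GM\le I^2(n+1)/\sqrt{3n}\le0.237n$, and $G\le n/2$. Thus $\D\ge0.16n\ge1$.
\end{proof}

Proposition \ref{prop:main} follows from Lemmas \ref{lem:near}, \ref{lem:mid} and \ref{lem:far}.

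\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:rigid}}

For a time interval $J$, let $X(J)=L^5_xL^{10}_t(\R\times J)$. We use two results of \cite{KPV}; see also \cite{FLP} and \cite[Lemma 2.1]{KKSV}. First, if $(\partial_t+\partial_x^3)v=\partial_xF$ on $J$ and $t_0\in J$, then
\begin{equation}\label{linear}
\|v\|_{L^\infty_tL^2_x}+\|v\|_{X(J)}\lesssim\|v(t_0)\|_{L^2}+\|F\|_{L^1_xL^2_t(\R\times J)}.
\end{equation}
Second, \eqref{eq} is locally well-posed in $H^1$, with an existence time depending only on the norm of the data, and with persistence of higher regularity. The solution and its derivative $u_x$ belong to $X(J)$ for compact $J$.

Minkowski's inequality gives $\sum\|v\|_{X(J_i)}^{10}\le\|v\|_{X(J)}^{10}$ for disjoint intervals $J_i\subset J$. So $J$ can be split into finitely many intervals on which the $X$ norm of $v$ is small, and their number is controlled by $\|v\|_{X(J)}$.

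For $s<d$, let $\W_s=\{u\in\W:S(u)\le s\}$. By \eqref{action}, there is $h_s<1$ such that
\begin{equation}\label{coercive}
\|u\|_{L^\infty}\le h_s,\qquad(1-h_s^8)\|u\|_{H^1}^2\le S(u)\le\|u\|_{H^1}^2\qquad\mbox{for }u\in\W_s.
\end{equation}
Thus $\W_s$ is closed, and a solution starting in $\W_s$ stays there and is global.

\begin{lem}\label{lem:well}
If $u_0\ne0$ satisfies \eqref{below}, then a rescaling of $u_0$ belongs to $\W$.
\end{lem}
\begin{proof}
The ratio $\|f\|_{L^{10}}^{10}/(\|f_x\|_{L^2}^4\|f\|_{L^2}^6)$ is maximal at $Q$; see \cite{Nagy,Weinstein}. So the second condition in \eqref{below} gives $\int u_0^{10}\,dx<\frac12\|\partial_xu_0\|_{L^2}^2$, and in particular $E(u_0)>0$. Rescale so that $E(u_0)=M(u_0)/3$. The first condition then says that $M(u_0)<I$, and hence $S(u_0)<d$.

Let $f_\tau=\tau^{1/2}u_0(\tau\cdot)$ for $0<\tau\le1$. Then
$$
S(f_\tau)=M(u_0)+\tau^2\|\partial_xu_0\|_{L^2}^2-\tau^4\int u_0^{10}\,dx
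$$
increases with $\tau$, so it is less than $d$. By \eqref{action}, $\|f_\tau\|_{L^\infty}$ never equals $1$. Hence $\|u_0\|_{L^\infty}<1$.
\end{proof}

It therefore suffices to prove both theorems for data in $\W$. We begin with the rigidity, which contains Theorem \ref{thm:rigid}.

\begin{thm}\label{thm:general}
Let $u$ be a solution in $\W$ such that $\{u(t,\cdot+x(t)):t\ge0\}$ is precompact in $H^1$. Then $u\equiv0$.
\end{thm}
\begin{proof}
Suppose that $u\not\equiv0$. The closure $\mathcal K$ of the translated orbit is a compact subset of the open set $\W\setminus\{0\}$. Let $v\in H^2$ have a translate in a small $H^1$ neighborhood of $\mathcal K$. By Proposition \ref{prop:main}, $\D(v)$ is bounded below by a positive constant. Since $w\ge\frac35$, we also have $\D(v)\ge\frac95\|v_{xx}\|_{L^2}^2-C$. Hence there is $\eta>0$ such that, for all such $v$,
\begin{equation}\label{uniform}
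\D(v)\ge\eta\big(1+\|v_{xx}\|_{L^2}^2\big).
\end{equation}

Since $u$ is bounded in $H^1$ and $u_t$ in $H^{-2}$, the map $t\mapsto u(t)$ is uniformly continuous in $L^2$. As the mass is concentrated around $x(t)$, this gives $|x(t)|\le C_1(1+t)$. As in \cite{ZLL}, we localize on a fixed interval whose length is proportional to the time. For large $T$ let $R=4C_1T$. Take $\zeta_0\in C_c^\infty(-2,2)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $[-1,1]$, and put $\zeta=\zeta_0(\cdot/R)$ and $\phi=\zeta^2$. Below, $o(1)$ tends to zero as $T\to\infty$, uniformly for $t\in[0,T]$.

Fix $n$ and $\kappa$ by \eqref{nk}. Since $\int(e-n\rho)\,dx=0$, compactness shows that $Z$ is bounded and that $Z(t,x(t)+y)\to0$ as $|y|\to\infty$, uniformly in $t$. Thus
\begin{equation}\label{small}
\int\phi wZ\,dx=o(1)T,\qquad\|u(t)\|_{H^1(|x|\ge R)}=o(1).
\end{equation}
We now replace $u$ by a smooth solution within $1/T$ of it in $C([0,T];H^1)$, keeping $n$ and $\kappa$. This does not affect \eqref{small}. By \eqref{local},
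$$
\frac d{dt}\int\phi wZ\,dx=\int\phi\ell\,dx+\int\phi'''wZ\,dx+\kappa\int\phi'\big(3Z_x\rho_x+Zj\big)\,dx.
$$
Let $v=\zeta u$. Then $v-u=o(1)$ in $H^1$, and $v_{xx}-\zeta u_{xx}=O(R^{-1})$ in $L^2$. In the last two integrals every term is $O(R^{-1})$ by the $H^1$ bound, except a multiple of
$$
\int\phi'uu_x^3\,dx=-\int\phi'\rho u_xu_{xx}\,dx-\frac12\int\phi''\rho u_x^2\,dx=O(R^{-1})\big(1+\|v_{xx}\|_{L^2}\big).
$$

Next we compare $\int\phi\ell\,dx$ with $\D(v)$. The constants \eqref{nk} and the weight $w$ associated with $v$ differ from those of $u$ by $o(1)$, uniformly in $x$. So the terms containing second derivatives differ by $o(1)(1+\|v_{xx}\|_{L^2}^2)$. For the quartic term, we use $\phi u_x^4\ge(v_x-\zeta'u)^4$ and $\|v_x\|_{L^4}^4\lesssim\|v_{xx}\|_{L^2}$. The remaining terms differ by $o(1)$, by \eqref{small}. Altogether,
$$
\frac d{dt}\int\phi wZ\,dx\ge\D(v)-o(1)\big(1+\|v_{xx}\|_{L^2}^2\big)\ge\frac\eta2
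$$
for large $T$, by \eqref{uniform}. Integration over $[0,T]$ contradicts \eqref{small}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Solutions in $\W$ satisfy $|u|<1$, so the nonlinearity can be estimated like the quintic one:
\begin{equation}\label{quintic}
\|u^8f\|_{L^1_xL^2_t(\R\times J)}\le\|u\|_{L^\infty(\R\times J)}^4\|u\|_{X(J)}^4\|f\|_{X(J)}.
\end{equation}

\begin{lem}\label{lem:basic}
There are $\varepsilon_0,A_0>0$ such that the following hold for every solution $u$ in $\W$.
\begin{itemize}
\item[(i)] If $\|u\|_{L^\infty(\R\times J)}\le2\varepsilon_0$, then $\|u\|_{X(J)}\le A_0$.
\item[(ii)] If $\|u\|_{X(\R)}<\infty$, then $u$ scatters in $H^1$ in both time directions.
\item[(iii)] Let $0\in J$, and let $\tilde u\in C(J;H^1)$ solve $\tilde u_t+(\tilde u_{xx}+5\tilde u^9)_x=F_x$ with $|\tilde u|\le2$ and $\|\tilde u\|_{X(J)}\le A$. If $\|u(0)-\tilde u(0)\|_{L^2}+\|F\|_{L^1_xL^2_t}$ is small enough in terms of $A$, then $\|u\|_{X(J)}\le A+1$.
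\end{itemize}
\end{lem}
\begin{proof}
Part (i) follows from \eqref{linear}, \eqref{quintic} and a continuity argument. Here the mass is at most $2d$ once $\varepsilon_0\le\frac14$.

For (ii), split $\R$ into finitely many intervals on which $\|u\|_X$ is small. Applying \eqref{linear} and \eqref{quintic} to $u_x$, we get $u_x\in X(\R)$. Then $u^9$ and $\partial_x(u^9)$ lie in $L^1_xL^2_t$, and \eqref{linear} shows that $e^{t\partial_x^3}u(t)$ is Cauchy in $H^1$ as $t\to\pm\infty$.

For (iii), put $z=u-\tilde u$, so that $|u^9-\tilde u^9|\lesssim|z|(\tilde u^4+z^4)$. Split $J$ into $O(1+A^{10})$ intervals on which $\|\tilde u\|_X$ is small. On each of them in turn, apply \eqref{linear} to $z$ and use a continuity argument.
\end{proof}

Let $s_*$ be the supremum of the $s<d$ for which $\|u\|_{X(\R)}$ is uniformly bounded over the solutions in $\W_s$. By (i) and \eqref{coercive}, $s_*>0$. By (ii) and Lemma \ref{lem:well}, it suffices to show that $s_*=d$. Suppose that $s_*<d$.

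\begin{lem}\label{lem:PS}
Let $u_l$ be solutions in $\W$ with $\limsup S(u_l)\le s_*$, $\|u_l\|_{X(\R)}\to\infty$ (infinite values are allowed), and $\|u_l(0)\|_{L^\infty}\ge\varepsilon_0$. Then, up to translations, a subsequence of $u_l(0)$ converges in $H^1$.
\end{lem}
\begin{proof}
After translating and passing to a subsequence, $u_l(0)=\psi+r_l$, where $\psi\ne0$ and $r_l\to0$ weakly in $H^1$ and locally uniformly. By \eqref{coercive} and the decay of $\psi$, the norms $\|\psi\|_{L^\infty}$ and $\|r_l\|_{L^\infty}$ stay below a constant less than $1$ for large $l$. By the Brezis--Lieb lemma,
$$
S(u_l)=S(\psi)+S(r_l)+o(1).
$$
Suppose that $\|r_l\|_{H^1}$ is bounded away from zero along a subsequence. Then $\psi$ and $r_l$ lie in $\W_s$ for some $s<s_*$ and all large $l$. So the solutions $v$ and $v_l$ with these data are bounded in $X(\R)$.

We claim that $v_l\to0$ locally uniformly in $(t,x)$. Indeed, $v_l$ is bounded in $L^\infty_tH^1$ and $\partial_tv_l$ in $L^\infty_tH^{-2}$, so the Arzel\`a--Ascoli theorem applies. Any limit $z$ lies in $X(\R)\cap L^\infty_tH^1$ and solves \eqref{eq} with zero data. By \eqref{linear} and \eqref{quintic}, $\|z\|_{X(J)}\lesssim\|z\|_{X(J)}^5$ for every $J\ni0$. By continuity in $J$, this forces $z=0$.

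Approximating $v$ in $X(\R)$ by continuous functions with compact support, we deduce that $\|vv_l\|_{L^{5/2}_xL^5_t}\to0$. Hence
$$
\|(v+v_l)^9-v^9-v_l^9\|_{L^1_xL^2_t}\lesssim\|vv_l\|_{L^{5/2}_xL^5_t}\big(\|v\|_{X(\R)}+\|v_l\|_{X(\R)}\big)^3\to0.
$$
By (iii) with $\tilde u=v+v_l$, the norms $\|u_l\|_{X(\R)}$ are bounded for large $l$, which is a contradiction.
\end{proof}

By the definition of $s_*$, there are solutions $u_l$ in $\W$ and compact intervals $J_l$ with $\limsup S(u_l)\le s_*$ and $\|u_l\|_{X(J_l)}\to\infty$. By (i), for large $l$ there is a first time in $J_l$ at which $\|u_l(t)\|_{L^\infty}\ge\varepsilon_0$. We translate this time to $0$. Again by (i), $\|u_l\|_{X([0,\infty))}\to\infty$. Lemma \ref{lem:PS} and (iii) then give a solution $u$ in $\W_{s_*}$ with
$$
\|u(0)\|_{L^\infty}\ge\varepsilon_0,\qquad\|u\|_{X([0,\infty))}=\infty.
$$

We show that the forward orbit of $u$ is precompact up to translations. Let $t_l\ge0$, and let $t_l'$ be the last time in $[0,t_l]$ at which $\|u(t)\|_{L^\infty}\ge\varepsilon_0$. By Lemma \ref{lem:PS}, a subsequence of $u(t_l')$ converges, up to translations, to some $\psi$. By (iii), the solution with data $\psi$ has infinite $X([0,\infty))$ norm. By (i), its $L^\infty$ norm exceeds $2\varepsilon_0$ at some time $\tau>0$. Continuous dependence then gives $t_l-t_l'\le\tau$ for large $l$. Using it once more, we see that a subsequence of $u(t_l)$ converges in $H^1$ up to translations.

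Choose $x(t)$ to be a maximum point of $|u(t)|$. Since the limits above are nonzero, the set $\{u(t,\cdot+x(t)):t\ge0\}$ is precompact in $H^1$. As $u\not\equiv0$, this contradicts Theorem \ref{thm:general}. Hence $s_*=d$, and Theorem \ref{thm:main} is proved.

\end{document}
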